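# Hydrodynamic limit and non-equilibrium fluctuations for Brownian hard spheres with depletion interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Brownian hard spheres in dimensions two and three, attracting each other through the Asakura–Oosawa depletion interaction. Pure hard spheres are a special case. At small but fixed volume fraction, we prove that the empirical density follows the equation $\partial_tu=\frac12\Delta P(u)$, where $P$ is the exact equilibrium pressure. The convergence is quantitative and uniform in time. We also prove that the density fluctuations out of equilibrium are asymptotically Gaussian. The main obstacle is jamming, which makes collision forces unbounded. We overcome it with a Hardy inequality that quantifies the erosion of a cluster from its highest point.

## 1. Introduction: the model and its configuration space

Let a cloud of colloids spread in a solvent. Collisions speed up the spreading, and the depletion attraction slows it down. One expects both effects to be summed up by a single equilibrium quantity, the osmotic pressure. But hard spheres can jam, and a few jammed spheres can carry an arbitrarily large force. Does the pressure really govern the evolution?

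### 1.1 The origin of the problem: a short heuristic

In the model of Asakura and Oosawa [AO], hard spheres are immersed in an ideal gas of small particles. Fradon, Kern, Rœlly and Zass [FKRZ] constructed a diffusion for this mixture. They also introduced a gradient dynamics for the spheres alone, in which the bath is replaced by the attraction it induces. Both constructions were extended to infinitely many spheres in [FZ]. We study the large-scale behaviour of the gradient dynamics.

By action and reaction, the net force on the spheres in a region acts through its boundary. If the system is locally in equilibrium at density $u$, the current should therefore be $-\frac12\nabla P(u)$.

A hard core obstructs this argument in two ways. The collision force is a local time, and it is not controlled by the local density. Moreover, there are locally jammed packings of arbitrarily small density [Ka], so the dynamics in a box need not be ergodic even when the box is almost empty.

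### 1.2 The mathematical model

Throughout, $d\in\{2,3\}$. The spheres have diameter $1$ and move in the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$. The set $\mathcal D$ of *admissible configurations* consists of the finite sets $\omega\subset\mathbb T_L$ whose points are at mutual distances at least $1$. We write $\omega\pm x$ for adding or removing a point, and call $x$ *free* if $\omega+x\in\mathcal D$.

Fix a size ratio $\rho\in[0,1)$ and a bath activity $\dot z\ge0$. Put $r=(1+\rho)/2$, and let $v_d$ be the volume of the unit ball. The *depletion energy* is

$$\mathcal E(\omega)=\mathrm{Vol}\Big(\bigcup_{x\in\omega}B(x,r)\Big)-|\omega|v_dr^d=\sum_{S\subset\omega,\ |S|\ge2}(-1)^{|S|-1}\,\mathrm{Vol}\Big(\bigcap_{x\in S}B(x,r)\Big).\tag{1.1}$$

Let $d\omega=\sum_n\frac1{n!}dx_1\cdots dx_n$ and $\mu=\mathbf 1_{\mathcal D}\,e^{-\dot z\mathcal E}d\omega$. The dynamics $X$ is the reflected diffusion

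$$dX_i=dW_i-\frac{\dot z}2\nabla_i\mathcal E(X)\,dt+\sum_j(X_i-X_j)\,dL_{ij},$$

where the $L_{ij}$ are collision local times. On a torus, $\mathcal D$ can have singular boundary points. We therefore define $X$ as the conservative diffusion associated with the closure of the form $\frac12\int|\nabla f|^2d\mu$ on Lipschitz functions [FOT].

Given a function $\lambda$ on $\mathbb T_L$, put $\zeta=e^\lambda$. The *local Gibbs measure* $\psi^\lambda$ is the probability measure proportional to $\prod_{x\in\omega}\zeta(x)\,\mu(d\omega)$. Its expectation $E$ satisfies the Georgii–Nguyen–Zessin formula

$$E\sum_{x\in\omega}F(x,\omega-x)=E\int F(x,\omega)\,\zeta(x)\,p(x,\omega)\,dx.\tag{1.2}$$

Here $p(x,\omega)=e^{-\dot z(\mathcal E(\omega+x)-\mathcal E(\omega))}\in[1,C]$ if $x$ is free, and $p=0$ otherwise. It depends only on $\omega\cap B(x,2)$, and equals $1$ if this set is empty. By (1.2), the $n$-point correlation function is at most $(C\max\zeta)^n$.

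For small constant activity $e^\lambda$, let $\mathsf u(\lambda)$ be the infinite-volume density, given by the Mayer series [Ru]. The *pressure* is the analytic function $P(u)=u+O(u^2)$ defined by $P(\mathsf u(\lambda))=\int_{-\infty}^\lambda\mathsf u$. Thus $P'(\mathsf u)=\mathsf u/\mathsf u'$.

In Section 2 we state the results and deduce them from one static inequality. Section 3 treats local Gibbs measures. Section 4 contains the two estimates that deal with jamming. The static inequality is proved in Section 5.

## 2. Macroscopic diffusion of the hard spheres

For hard rods on the line, the hydrodynamic limit is due to Rost [Ro], and large deviations are proved in [GNP]. Both works shrink the rods to points, which is possible only in dimension one. For soft potentials, hydrodynamics is studied in [Va, BL, Uc] and equilibrium fluctuations in [Sp]. For hard spheres in dimensions two and three, Bruna and Chapman [BC] derived the first correction to the heat equation by matched asymptotics. We know of no earlier proof of a hydrodynamic limit for Brownian hard spheres at positive volume fraction in dimension $d\ge2$.

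Our starting point is Yau's comparison with local Gibbs measures [Ya]. From the work of Jara and Menezes on exclusion processes [JM] we take two ideas: flows give sharp entropy bounds, and such bounds give access to fluctuations when $d\le3$.

### 2.1 The limit equation and the fluctuations around it

Let $v_0:\mathbb T_1\to(0,\frac12]$ be smooth. For small $\varepsilon>0$, let $u$ solve

$$\partial_tu=\tfrac12\Delta P(u),\qquad u_0=\varepsilon v_0.\tag{2.1}$$

Functions on $\mathbb T_1$ are regarded as functions on $\mathbb T_L$ through $x\mapsto x/L$. Put $\lambda_t=\mathsf u^{-1}(u_t)$ and $\psi_t=\psi^{\lambda_t}$, and start $X$ with law $\psi_0$. Define

$$\pi_t=L^{-d}\sum_{x\in X(tL^2)}\delta_{x/L},\qquad \mathsf r_L=\begin{cases}\log L,&d=2,\\1,&d=3,\end{cases}\qquad k_L=L^{d-2}\,\mathsf r_L.$$

**Theorem 2.1.** There is $\varepsilon_0>0$ such that the following holds for every fixed $\varepsilon\le\varepsilon_0$. For some constant $K$ and all large $L$, the relative entropy satisfies

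$$\sup_{t\ge0}H\big(\mathrm{Law}\,X(tL^2)\,\big|\,\psi_t\big)\le Kk_L,$$

and for every bounded measurable $\varphi$,

$$\sup_{t\ge0}\mathbb E\big[\langle\pi_t-u_t,\varphi\rangle^2\big]\le K\|\varphi\|_\infty^2\,\mathsf r_LL^{-2}.$$

If $d=2$, then $\varepsilon_0$ depends only on $\rho$ and $\dot z$. If $d=3$, it also depends on $v_0$.

For smooth $\varphi$ and $s\le t$, let $\varphi_{s,t}$ solve, on $\mathbb T_1$,

$$\partial_s\varphi_{s,t}+\tfrac12P'(u_s)\Delta\varphi_{s,t}=0,\qquad\varphi_{t,t}=\varphi.\tag{2.2}$$

**Theorem 2.2.** For $\varepsilon\le\varepsilon_0$, the field $Y_t(\varphi)=L^{d/2}\langle\pi_t-u_t,\varphi\rangle$ converges in finite-dimensional distributions to a centred Gaussian field. The limiting covariance of $Y_t(\varphi)$ and $Y_{t'}(\varphi')$ is

$$\int\frac{u_0}{P'(u_0)}\,\varphi_{0,t}\,\varphi'_{0,t'}+\int_0^{t\wedge t'}\!\!\int u_s\,\nabla\varphi_{s,t}\cdot\nabla\varphi'_{s,t'}\,ds.$$

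In other words, the limit solves $\partial_tY=\frac12\Delta(P'(u)Y)+\operatorname{div}(\sqrt u\,\dot W)$, where $\dot W$ is a vector space-time white noise.

**Example 2.3.** The collective diffusivity is $\frac12P'(u)$, and the virial expansion gives

$$P'(u)=1+\Big(v_d-\int_{|x|\ge1}\big(e^{\dot z\,\mathrm{Vol}(B(0,r)\cap B(x,r))}-1\big)dx\Big)u+O(u^2).$$

For $\dot z=0$, this is the correction found in [BC]. For $\rho>0$, the coefficient of $u$ changes sign exactly once as $\dot z$ grows. Beyond that value, depletion outweighs collisions at low density.

We make no claim about high densities or about the two-type dynamics. The dependence on $v_0$ in dimension three arises because $k_L=L$ is also the order of the entropy cost of a chain of spheres winding around the torus.

### 2.2 Reduction to a static inequality

Fix $M\ge1$. A function on $\mathbb T_L$ is *slow* if it is $\hat\xi(x/L)$ with $\|\hat\xi\|_{C^2}\le M$. Let $\lambda,\eta$ be functions and $V$ a vector field on $\mathbb T_L$. The triple $(\lambda,V,\eta)$ is *adapted* if $L\nabla\lambda$, $LV$ and $L^2\eta$ are slow, and

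$$\varepsilon/M\le e^\lambda\le\varepsilon,\qquad\operatorname{div}\big(\mathsf u(\lambda)V\big)=\mathsf u'(\lambda)\,\eta.\tag{2.3}$$

With expectations taken under $\psi=\psi^\lambda$, set

$$I(g)=E|\nabla g|^2,\qquad\mathcal A(h)=-E\sum_{x\in\omega}V(x)\cdot\nabla_xh-\mathrm{Cov}\Big(\sum_{x\in\omega}\eta(x),\,h\Big).$$

From now on, constants $C$ depend only on $d,\rho,\dot z$. Constants $C_M$ may also depend on $M$, but not on $\varepsilon$. We assume $\varepsilon\le\varepsilon_*$, where $\varepsilon_*$ is small and depends only on $d,\rho,\dot z$. We take $L$ large in terms of $M$ and $\varepsilon$.

**Proposition 2.4.** There are $C_1,\delta>0$, depending only on $M,d,\rho,\dot z$, with the following property. Let

$$k\in[\log L,\,L^{1/3}]\ \text{ if }d=2,\qquad k\in[\sqrt\varepsilon L,\,\delta L]\ \text{ if }d=3.$$

For each adapted triple there is an event $\mathcal B$ with $\psi(\mathcal B)\le e^{-k}$ such that, for all Lipschitz $g$,

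$$\mathcal A(g^2)\le I(g)+C_1kL^{-2}E[g^2]+L^{10}E[g^2\mathbf 1_{\mathcal B}].\tag{2.4}$$

The inequality extends by continuity to the domain of the Dirichlet form. The event constructed in the proof depends measurably on the data.

*Proof of Theorems 2.1 and 2.2.* We proceed in four steps.

**Step 1:** *Choice of the parameters.*

We may assume that $P'\in[\frac12,2]$ and $e^\lambda\le2\mathsf u(\lambda)$ in the relevant range. The function $v=u/\varepsilon$ solves $\partial_tv=\frac12\operatorname{div}(P'(\varepsilon v)\nabla v)$. By standard parabolic theory [LSU], it stays between $\min v_0$ and $\max v_0$, and each of its derivatives is bounded uniformly in $t$ and $\varepsilon$. It tends to its mean in $L^2$ at rate $e^{-\pi^2t}$. By interpolation, each derivative is $O(e^{-t})$.

Let $\varphi_t$ be either zero or a solution of (2.2) on a bounded time interval. With gradients taken on $\mathbb T_L$, put

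$$V_t=\tfrac12\nabla\lambda_t+\nabla\varphi_t,\qquad\eta_t=L^{-2}\partial_t(\lambda_t-2\varphi_t)+\nabla\varphi_t\cdot\nabla\lambda_t.$$

Equations (2.1) and (2.2) give the identity in (2.3). Hence $(\lambda_t,e^tV_t,e^t\eta_t)$ is adapted for some $M$ determined by $v_0$, provided that $\varphi$ is first multiplied by a small constant.

Set $k_0=100\log L$ if $d=2$, and $k_0=\sqrt\varepsilon L$ if $d=3$. Let

$$k(t)=k_0\exp\big(2C_1(1-e^{-t})\big).$$

This is in the range of Proposition 2.4 if $d=2$. If $d=3$, it is in that range as soon as $e^{2C_1}\sqrt\varepsilon\le\delta$. This fixes $\varepsilon_0$.

Let $\mathcal B_t$ be the union of the three events given by the proposition for the test functions $0,\varphi,-\varphi$. Define the killing rate $\kappa_t=\frac12e^{-t}L^{12}\mathbf 1_{\mathcal B_t}$.

**Step 2:** *An $L^2$ bound for the killed process.*

Put $F_t(\omega)=\sum_{x\in\omega}\varphi_t(x)-\int_{\mathbb T_L}\varphi_tu_t$, and write Fukushima's decomposition

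$$F_t(X(tL^2))=F_0(X(0))+\mathcal M_t+R_t.\tag{2.5}$$

The martingale $\mathcal M$ has bracket $L^2\int_0^t|\nabla F_s|^2(X(sL^2))\,ds$. Let $f_t$ be the $\mu$-density of the law of $X(tL^2)$ weighted by $\exp(R_t-\int_0^t\kappa_s\,ds)$. It is the variational solution of

$$\frac d{dt}\int fG\,d\mu=-\frac{L^2}2\int\big(\nabla f\cdot\nabla G+\nabla F\cdot\nabla(fG)\big)d\mu+\int(\partial_tF-\kappa)fG\,d\mu.$$

Indeed, by (2.5), $e^{-F}f$ is obtained by a Girsanov and Feynman–Kac transform with the bounded drift $-L^2\nabla F$ and the bounded potential $\frac12L^2|\nabla F|^2-\kappa$.

Let $g_t$ be the density of $f_t\mu$ with respect to $\psi_t$, so that $g_0=1$. Testing the equation with $G=g_t$ gives

$$\frac d{dt}E[g_t^2]=L^2\big(\mathcal A_t(g_t^2)-I(g_t)\big)-2E[\kappa_tg_t^2]+\gamma_tE[g_t^2].$$

Here $E$ refers to $\psi_t$, and $\mathcal A_t$ to $(\lambda_t,V_t,\eta_t)$. If $\varrho_t$ is the intensity of $\psi_t$, then

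$$\gamma_t=\int_{\mathbb T_L}\big(2\partial_t\varphi_t-L^2\nabla\varphi_t\cdot\nabla\lambda_t\big)(\varrho_t-u_t).$$

By Lemma 3.2 below, $\gamma_t=O(L^{d-2})$. Inequality (2.4) now yields

$$\log E[g_t^2]\le\tfrac12k(t)+\int_0^t\gamma_s\,ds.\tag{2.6}$$

**Step 3:** *The killing is negligible.*

Apply Step 2 with the test function $0$, for which $\gamma=0$. By Cauchy–Schwarz, the probability of ever being killed is

$$\int_0^\infty E[\kappa_tg_t]\,dt\le L^{12}\int_0^\infty e^{-t}e^{k(t)/4}e^{-k(t)/2}\,dt\le L^{-13}.\tag{2.7}$$

The $\psi_t$-density of the true law is therefore $g_t+g'_t$, with $g_t'\ge0$ and $Eg'_t\le L^{-13}$. This density is at most $e^{O(L^d)}$ by the maximum principle. Convexity and Jensen's inequality bound the relative entropy by

$$E[g_t\log 2g_t]+E[g'_t\log 2g'_t]\le\tfrac12k(t)+O(1).$$

This is the first assertion of Theorem 2.1. By Lemmas 3.1 and 3.2, $Y_t(\varphi)/\|\varphi\|_\infty$ is sub-Gaussian under $\psi_t$, uniformly in $t$ and $L$. The entropy inequality, applied to a small multiple of its square, gives the second assertion.

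**Step 4:** *Fluctuations.*

Applying (2.6) to $\pm\varphi$ gives $\mathbb E\exp(\pm R_t-\int_0^t\kappa_s\,ds)\le e^{O(k_L)}$. Together with (2.7), this shows that $R_t=O(k_L)=o(L^{d/2})$ in probability. Thus, for every smooth $\varphi$,

$$Y_t(\varphi)=Y_0(\varphi_{0,t})+L^{-d/2}\mathcal M_t+o_{\mathbb P}(1).$$

By Theorem 2.1, the brackets of these rescaled martingales converge in probability to the second term of the stated covariance. They are also uniformly bounded. Using exponential martingales, we conclude that the limits are jointly Gaussian and independent of the initial field.

Finally, Lemma 3.2 gives

$$\frac d{ds}\log\mathbb Ee^{sY_0(\varphi)}=L^{-d/2}\int_{\mathbb T_L}\varphi\,\big(\varrho^{\lambda_0+sL^{-d/2}\varphi}-u_0\big)\longrightarrow s\int_{\mathbb T_1}\mathsf u'(\lambda_0)\varphi^2,$$

locally uniformly in $s$. So $Y_0$ has the required Gaussian limit. ∎

## 3. Local Gibbs measures at low activity

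Partition $\mathbb T_L$ into equal cubes $Q_c$, $c\in\Gamma$, of side $b\in[10,11]$. We call them *cells* and identify $c$ with the centre of $Q_c$. Subdivide the cells into cubes of side in $[\frac14,\frac12]$, called *sites*. A site holds at most one point.

A *monomial* is a bounded function on $\mathcal D$ that depends only on the points in a given set of sites, its *support*, and vanishes unless all these sites are occupied. Constants are monomials, and so are products of monomials. By inclusion–exclusion, a function $F$ of $l$ sites is a sum of $2^l$ monomials bounded by $2^l\|F\|_\infty$.

For $\alpha\in(0,1]$ put

$$\|F\|_{y,\alpha}=\inf\sum_i\|F_i\|_\infty e^{\alpha\ell_i},$$

where the infimum is over decompositions $F=\sum_iF_i$ into monomials supported in $B(y,\ell_i)$. Write $D_xh=h(\omega+x)-h(\omega)$.

The next lemma is a dual form of the Kirkwood–Salsburg iteration [Ru].

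**Lemma 3.1.** Let $\zeta\le\varepsilon$.

(a) If $\|F\|_{y,\alpha}\le1$, there is $m_F(x,\omega)$, vanishing unless $x$ is free, such that for all bounded $h$,

$$\mathrm{Cov}(F,h)=E\int m_F(x,\omega)\,D_xh\,dx.$$

Moreover $m_F=\sum_im_i$ with $\sum_i\|m_i\|_\infty e^{\alpha\ell_i}\le C\varepsilon$. Each $m_i(x,\cdot)$ is a monomial with a fixed support in $B(y,\ell_i)$, and it vanishes for $x\notin B(y,\ell_i)$.

(b) If $\|F_c\|_{c,1/3}\le1$ for all $c$, then for all $a\in\mathbb R^\Gamma$,

$$E\exp\sum_ca_c(F_c-EF_c)\le e^{C|a|^2}.$$

*Proof.* (a) Let $F$ be a monomial supported in $B(y,\ell)$, and let $\sigma$ be a site of its support. Put

$$m(x,\omega)=\mathbf 1_\sigma(x)\,\zeta(x)\,p(x,\omega)\,F\big((\omega\setminus\sigma)+x\big),\qquad F'=\int m(x,\cdot)\,dx,$$

where $F$ is extended by zero outside $\mathcal D$. By (1.2),

$$E[Fh]=E\int m\,D_xh\,dx+E[F'h].$$

Expand $p(x,\cdot)$ into monomials. Then $m(x,\cdot)$ and $F'$ are sums of at most $C$ monomials, supported in $B(y,\ell+4)$ and bounded by $C\varepsilon\|F\|_\infty$.

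Repeat this operation on each monomial of $F'$ with non-empty support. Each round multiplies the weighted sum of sup norms by at most $Ce^4\varepsilon\le\frac12$. In the limit, $E[Fh]=E\int m_FD_xh\,dx+\text{const}\cdot Eh$. Taking $h=1$ shows that the constant is $EF$.

(b) Terms with $|a_c|>1$ are bounded by $2a_c^2$, so assume that all $|a_c|\le1$. Put $F=\sum_ca_cF_c$ and $\tilde a(x)=\sum_c|a_c|e^{-|x-c|/3}$. Both $|m_F(x,\cdot)|$ and $|D_xF|$ are at most $C\tilde a(x)\le C$. For $s\in[0,1]$, part (a) gives

$$\mathrm{Cov}(F,e^{sF})\le Cs\Big(\int\tilde a^2\Big)Ee^{sF}\le Cs|a|^2Ee^{sF}.$$

Divide by $Ee^{sF}$ and integrate in $s$. ∎

**Lemma 3.2.** Let $e^\lambda\le\varepsilon$, and let $L\nabla\lambda$ and $\xi$ be slow. Write $\varrho^\lambda$ for the intensity of $\psi^\lambda$. For $|s|\le1/M$, up to errors at most $C_M\varepsilon L^{-2}$,

$$\varrho^{\lambda+s\xi}=\mathsf u(\lambda+s\xi),\qquad\partial_s\varrho^{\lambda+s\xi}\big|_{s=0}=\mathsf u'(\lambda)\xi,\qquad L\nabla\varrho^\lambda=L\nabla\mathsf u(\lambda).$$

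*Proof.* We have $\varrho^\lambda(x)=\zeta(x)Ep(x,\cdot)$. Collecting the constants produced in each round of the preceding iteration gives $\varrho^\lambda(x)=\sum_{j\ge1}\varrho_j(x;\zeta)$. Here $\varrho_j$ is a homogeneous polynomial of degree $j$ in the restriction of $\zeta$ to $B(x,4j)$. It is bounded by $(C\|\zeta\|_\infty)^j$, also for complex $\zeta$.

These polynomials are the Taylor coefficients of the intensity. They are therefore covariant under translations and point reflections, and independent of $L$ for $j\le L/10$. Terms with larger $j$ are exponentially small.

On $B(x,4j)$, the function $\zeta-\zeta(x)$ is an odd linear function of size $C_M\varepsilon j/L$, plus a remainder of size $C_M\varepsilon j^2/L^2$. By reflection symmetry, the odd part does not contribute at first order. Cauchy's estimates give

$$|\varrho_j(x;\zeta)-\varrho_j(x;\zeta(x))|\le C_M(C\varepsilon)^jj^2L^{-2}.$$

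The same argument applies to $\zeta e^{s\xi}$ for complex $|s|\le1/M$. Summing over $j$ proves the first formula. Cauchy's formula in $s$ gives the second. The third follows from the second, with $\xi=L\partial_i\lambda$, and translation covariance. ∎

## 4. Moving a sphere through a crowded configuration

Call the last coordinate the *height*. The highest sphere of a group can be lifted without hitting the others. Both estimates of this section rest on this fact. A related "exterior condition" is used for kinetically constrained spin models in [MT].

Two cells are *neighbours* if their closures meet. Paths, connectedness and distances between cells refer to this relation. An *animal* is a connected set of cells. At most $C^n$ animals of $n$ cells contain a given cell.

A cell is *open* if neither it nor any neighbour holds a point. An *obstacle* is a connected component of the non-open cells. An obstacle $O$ holding $n_O$ points has at most $3^dn_O$ cells.

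The convex hull of two neighbouring open cells is free. By Poincaré's inequality, the averages of a function $F$ over the two cells differ by at most $C$ times the $L^2$ norm of $\nabla F$ on this hull.

**Lemma 4.1.** Consider a finite configuration in $\mathbb R^d$, and a path between two open cells that are not enclosed by any obstacle. The two cells are joined by an open path, each of whose cells lies on the given path or is a neighbour of an obstacle that it meets.

*Proof.* For a finite animal $O$, its neighbours in the unbounded component of its complement form a connected set [Ti]. If $O$ is an obstacle, these cells are open. At the first obstacle met, use them to bypass the part of the path between the first entry and the last exit. Repeat. ∎

### 4.1 Local rearrangements

Let $n_c(\omega)$ be the smallest $n\ge1$ such that every animal containing $c$ and having at most $1000n$ cells holds fewer than $n$ points. It is non-decreasing in $\omega$.

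Let $c^*$ be the first open cell in the vertical column that starts at $c$. Let $T(c,n)$ be the box of cells $c+bj$ with $|j_i|\le1$ for $i<d$ and $-1\le j_d\le100n$.

Suppose that $n_c=n$. A point makes at most three cells of a column non-open. Hence, if $c'$ is $c$ or one of its neighbours, $c'^*$ is among the first $3n$ cells of its column. In particular it lies in $T(c,n)$.

Let $\nu_\omega$ be the sum of Lebesgue measure and the surface measures of the spheres $\partial B(y,1)$, $y\in\omega$, restricted to free positions. It gives mass at most $C$ to each cell.

**Lemma 4.2.** Let $L\nabla\lambda$ be slow. There is $C_0\ge1$, depending only on $d,\rho,\dot z$, such that for $n\le\log L$ and Lipschitz $g$,

$$E\sum_{c:\,n_c=n}\zeta(c)\iint_{T(c,n)^2}\big(g(\omega+x)-g(\omega+y)\big)^2\,\nu_\omega(dx)\,\nu_\omega(dy)\le C_0^n\,I(g).$$

*Proof.* Fix $c$ and put $T=T(c,n)$. Let $S$ consist of the points of $\omega$ that are linked to $T$ by a chain of points with steps of at most $10$ cells. If $|S|\ge n$, some animal containing $c$, with at most $|T|+10n\le1000n$ cells, would hold $n$ points. So $l:=|S|+1\le n$.

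Fix the cells of the points of $S$, with multiplicities, and the cells of $x$ and $y$. Call these cells *marked*. There are at most $C^n$ choices. Let $\Delta$ be the animal of cells within distance $5$ of $T$ or of a marked cell. The configuration $\omega'=\omega\setminus S$ does not interact with points in $\Delta$. We keep it fixed and omit it from the notation.

Choose *parking cells* $P_1,\dots,P_l$ in the central column of $T$. We require them to be at least $10$ layers apart, and more than $10$ layers from every marked cell. This is possible because $10n+1-3(n+1)\ge n$. Let $\bar g$ be the average of $g$ over $P_1\times\dots\times P_l$, and set

$$\mathcal I=\int_{S'\subset\Delta,\ |S'|=l}\mathbf 1_{\mathcal D}(S')\sum_{y\in S'}|\nabla_yg|^2\,dS'.$$

We compare both $g(S+x)$ and $g(S+y)$ with $\bar g$.

*Volume estimate.* Label the $l$ points. Let $Z_i$ be the union of the marked cell of point $i$ and its neighbours. We claim that

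$$\int_{Z_1\times\dots\times Z_l}\mathbf 1_{\mathcal D}\,(g-\bar g)^2\le C^n\mathcal I.\tag{4.1}$$

Move the points one at a time, from the highest to the lowest, sending point $i$ to a uniform position in $P_i$. Consider the move of point $i$, with the other $l-1$ points fixed.

First lift it by $3b$. This increases its distances to the unparked points and keeps it far from the parked ones. The whole horizontal layer of its new cell is open for the other $l-1$ points. The same holds for the layer of $P_i$. So neither cell is enclosed, and Lemma 4.1 provides an open path between them inside $\Delta$, of length at most $Cn$.

The lift preserves Lebesgue measure. Integrating along it, and using Poincaré's inequality along the path, we bound the integrated squared increment of $g$ by $Cn\int|\nabla_ig|^2$. The last integral is over the free positions of point $i$ in $\Delta$.

There are at most $l2^l$ choices for $i$ and the set of points already parked. The former positions of parked points contribute a volume at most $C^n$. Since a cell holds boundedly many points, passing from labelled to unlabelled integrals also costs at most $C^n$. This proves (4.1).

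*Surface estimate.* Suppose that the added point touches a point of $\omega$, necessarily in $S$. Dilate all $l$ points about $c$ by a factor $1+t$, with $0\le t\le1/(Cn)$. The configuration stays admissible and in $\prod_iZ_i$. The touching pair is now at distance $1+t$. Hence the dilation is an injective map from the product of the contact hypersurface and the $t$-interval, with Jacobian bounded below.

The one-dimensional trace inequality in $t$ bounds the surface integral of $(g-\bar g)^2$ by

$$C^n\int_{\prod_iZ_i}\mathbf 1_{\mathcal D}\big((g-\bar g)^2+|\nabla g|^2\big)\le C^n\mathcal I.$$

*Conclusion.* The Gibbs weight of any $l$ admissible points in $\Delta$ lies between $C^{-n}\zeta(c)^l$ and $C^n\zeta(c)^l$. Integrate over $\omega'$ and sum over the marked cells. The contribution of $c$ is then at most $C^nE\sum_{y\in\omega\cap B(c,Cn)}|\nabla_yg|^2$. Summing over $c$ completes the proof. ∎

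Fix $a_*\in(0,1)$ with $a_*\log(2C_0)\le1/100$. Set

$$n_*=\lfloor a_*\log L\rfloor,\qquad w_c=(2C_0)^{n_c\wedge n_*}\le L^{1/100}.$$

A cell is *good* if $n_c\le n_*$, and *bad* otherwise. Lemma 4.2 gives

$$E\sum_{c\text{ good}}\frac{\zeta(c)}{w_c}\iint_{T(c,n_c)^2}\big(g(\omega+x)-g(\omega+y)\big)^2\,\nu_\omega(dx)\,\nu_\omega(dy)\le I(g).\tag{4.2}$$

### 4.2 Erosion of large clusters: a Hardy inequality

Call $c$ *$n$-crowded* if some animal containing $c$, with at most $3^d\cdot1000n$ cells, holds at least $n$ points. Let $\mathcal H$ be the event that some cell is $n_*$-crowded.

**Proposition 4.3.** Let $\varepsilon/M\le\zeta\le\varepsilon$, and put $\beta=(d-1)/2$. There is an event $\mathcal B_0$ with $\psi(\mathcal B_0)\le e^{-L^\beta/20}$ such that, for Lipschitz $g$,

$$E[g^2\mathbf 1_{\mathcal H}]\le C_M\,\mathsf r_L\,I(g)+CL^{-7}E[g^2]+C_ME[g^2\mathbf 1_{\mathcal B_0}].$$

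In dimension three, it is essential that the coefficient of $I(g)$ does not grow with $L$.

For a finite set $S$, let $\tau(S)$ be the minimum of $\sum_e|e|^\beta$ over its spanning trees. Cayley's formula gives

$$\int_{|S|=n}e^{-\tau(S+x)/2}\,dS\le C^n.\tag{4.3}$$

Let $\Lambda$ be a large constant depending only on $d,\rho,\dot z$. A position $x$ is *exposed* in $\omega$ if $\tau(S+x)>\Lambda|S|$ for every non-empty $S\subset\omega\cap B(x,L/8)$ lying strictly higher than $x$. We first show that a sphere at an exposed position can escape.

**Lemma 4.4.** Fix $\omega$. Let $q:\mathbb T_L\to[0,1]$ vanish outside the free exposed positions. For Lipschitz $F$,

$$\int qF^2\le C\Big(1+\mathsf r_L\int q\Big)\int_{\rm free}|\nabla F|^2+CL^{-d}\Big(\int q\Big)\int_{\rm free}F^2.$$

*Proof.* Fix an exposed $x$. Consider the obstacles formed by the points of $\omega\cap B(x,L/8)$ higher than $x$. None of these points is within distance $\Lambda$ of $x$.

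Suppose that $j$ obstacles, each with at least $n$ points, meet $B(x,s)$, where $s\ge1$. In each of them, choose $n$ points with $\tau\le Cn$, including one within distance $s+C$ of $x$.

Any $j+1$ points in a ball of radius $Cs$ have $\tau\le Cs^\beta j^{1-\beta/d}$. To see this, join a closest pair, delete one of its points, and iterate. Exposure therefore gives

$$\Lambda jn\le Cjn+Cs^\beta j^{1-\beta/d},\qquad\text{so}\qquad j\le Cs^d(\Lambda n)^{-d/\beta}.$$

The exponent $d/\beta$ is $4$ for $d=2$ and $3$ for $d=3$. Hence the obstacles meeting $B(x,s)$ satisfy

$$\operatorname{diam}O\le\frac{Cs}\Lambda,\qquad\sum_On_O^2\le\frac{Cs^d}{\Lambda^3},\qquad\sum_On_O^3\le Cs^d(\log2s)^{d-2},\tag{4.4}$$

with $C$ independent of $\Lambda$.

Let $c_0(x)$ be the cell containing $x+100b\,e_d$. For large $\Lambda$ it is open, and by the first bound it is not enclosed. An obstacle contains or encloses at most $Cn_O^2$ cells. By the second bound, at least half of the cells centred in $B(x+\frac L{20}e_d,\frac L{100})$ are open and not enclosed.

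Choose one of these cells uniformly at random. Join it to $c_0(x)$ by a straight segment, and use Lemma 4.1 to obtain a self-avoiding open path. By the diameter bound, a cell of this path at distance $s$ from $x$ is at height at least $s/4$ above $x$, and lies in $B(x,L/10)$. So the path is open for the whole of $\omega$.

The segment meets a given cell at distance $s$ with probability at most $Cs^{1-d}$. The path therefore visits such a cell $c$ with probability

$$\vartheta_c\le Cs^{1-d}\Big(1+\sum_{O\text{ neighbouring }c}n_O\Big).$$

Summing over dyadic $s\le L$ and using (4.4),

$$\sum_c\vartheta_c^2\le C\sum_ss^{2-d}(\log2s)^{d-2}\le C\mathsf r_L.$$

Telescope the cell averages $\bar F_c$ along the path, average over the path, and apply Cauchy–Schwarz. This gives

$$\bar F_{c_0(x)}^2\le C\mathsf r_L\int_{\rm free}|\nabla F|^2+CL^{-d}\int_{\rm free}F^2.$$

Finally, the vertical segment from a free exposed $x$ to $x+100b\,e_d$ is free. Since $q\le1$, integration along it and Poincaré's inequality give

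$$\int q(x)\big(F(x)-\bar F_{c_0(x)}\big)^2dx\le C\int_{\rm free}|\nabla F|^2.$$

The last two displays prove the lemma. ∎

*Proof of Proposition 4.3.* We construct an increasing weight that is large on $\mathcal H$ and is carried largely by exposed points. Almost surely, all heights are distinct. Write $S'\succ S$ if every point of $S'$ is higher than every point of $S$.

**Step 1:** *Ladders.*

Put $A=2e^\Lambda$. For $S\succ x$ in $\mathbb R^d$, define

$$v(x;S)=A^{|S|}\int_{S'\succ S+x}\theta^{|S'|}\,e^{-\tau(S+S'+x)}\,dS',$$

where the integral includes $S'=\emptyset$. Take $\theta=1/(2C)$ with $C$ from (4.3), so that $v(x;\emptyset)\le2$. Keeping only $S'=\emptyset$, or singling out the lowest point of $S'$, we obtain

$$v(x;S)\ge A^{|S|}e^{-\tau(S+x)},\qquad\int_{y\succ S+x}v(x;S+y)\,dy\le\frac A\theta\,v(x;S).\tag{4.5}$$

A *ladder* consists of a point $x_0\in\omega$ and $j\ge0$ non-empty sets $S_i\subset\omega\cap B(x_0,L/4)$ with $S_j\succ\dots\succ S_1\succ x_0$. Let $x_i$ be the highest point of $S_i$. The ladder has *top* $x_j$ and *weight* $\prod_{i=1}^jv(x_{i-1};S_i)$.

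Let $W$ be the total weight of all ladders, and $W_x$ the weight of those with top $x$. Removing the top of a ladder with $j\ge1$ either shortens or deletes its last set. So (4.5) gives

$$\int W_x(\omega+x)\,dx\le L^d+\frac{3A}\theta\,W(\omega).\tag{4.6}$$

On $\mathcal H$ there are $n_*$ points with $\tau\le Cn_*$. Taking the lowest as $x_0$ and the others as $S_1$, we get $W\ge A^{n_*-1}e^{-Cn_*}\ge L^{10}$, provided that $\Lambda$ is large. We now fix $\Lambda$.

**Step 2:** *Ladders with an exposed top.*

Let $W_{\rm far}$ be the weight of the ladders with $|x_j-x_0|>L/8$. Any other ladder whose top is not exposed can be extended by a set $S$ with $\tau(S+x_j)\le\Lambda|S|$. This extension is injective and at least doubles the weight. Hence

$$W\le2\sum_{x\in\omega\text{ exposed}}W_x+2W_{\rm far}.\tag{4.7}$$

In the integral defining $v(x_{i-1};S_i)$ we have $\tau\ge|x_i-x_{i-1}|^\beta$. For a ladder counted in $W_{\rm far}$, these lower bounds sum to at least $(L/8)^\beta$. The correlation bound and (4.3) therefore give

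$$EW_{\rm far}\le L^de^{-\frac12(L/8)^\beta}\sum_{j\ge1}(CA\varepsilon)^j.$$

Let $\mathcal B_0$ be the event that $W_{\rm far}>1$, or that $\sum_{y\in\omega}1/\zeta(y)$ exceeds its mean by $L^d$. That mean is at most $CL^d$. The last display and Lemma 3.1(b) give the stated bound on $\psi(\mathcal B_0)$.

**Step 3:** *Removing the top.*

Put $G=W/(W+L^{10})$. This function is non-decreasing in $\omega$, and $G\ge\frac12$ on $\mathcal H$. For free exposed $x$, let

$$q(x,\omega)=\frac{W_x(\omega+x)}{W(\omega+x)+L^{10}},$$

and let $q=0$ otherwise. By (4.6) and (4.7),

$$\int q\,dx\le C(G+L^{-7}),\qquad G\le2\sum_{x\in\omega}q(x,\omega-x)+2L^{-10}+\mathbf 1_{\mathcal B_0}.$$

Apply (1.2), then Lemma 4.4 with $F(x)=g(\omega+x)$, and then (1.2) in the opposite direction. Since $G$ is monotone,

$$E\Big[g^2\sum_{x\in\omega}q(x,\omega-x)\Big]\le C_M\mathsf r_LI(g)+C\varepsilon\,E\Big[g^2(G+L^{-7})\,L^{-d}\sum_{y\in\omega}\frac1{\zeta(y)}\Big].$$

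The factor $L^{-d}\sum_y1/\zeta(y)$ is at most $C$ outside $\mathcal B_0$, and at most $C_M/\varepsilon$ everywhere. For small $\varepsilon_*$, the resulting term $C\varepsilon E[g^2G]$ can be absorbed into $E[g^2G]$. The proposition follows. ∎

## 5. Proof of the static inequality

We now prove Proposition 2.4. Define the *contact measure*

$$\Sigma(F)=E\sum_{y\in\omega}\int_{|x-y|=1}F(x,y,\omega+x)\,\zeta(x)\,p(x,\omega)\,dS(x).$$

By (1.2), it is symmetric in $x$ and $y$. Let $U=(U_x(\omega))_{x\in\omega}$ be a Lipschitz vector field. The divergence theorem on the set of free positions gives

$$-E\sum_xU_x\cdot\nabla_xh=E\Big[h\sum_x\big(\operatorname{div}_xU_x+U_x\cdot(\nabla\lambda(x)-\dot z\nabla_x\mathcal E)\big)\Big]+\tfrac12\Sigma\big(h\,(U_x-U_y)\cdot(x-y)\big).\tag{5.1}$$

**Step 1:** *A cut-off.*

Let $d_\infty$ be the distance between unlabelled configurations given by the largest displacement in an optimal matching. It is infinite between configurations of different sizes. Let $\mathcal C$ be the set of configurations containing at least $k$ points connected by links of length at most $2$. Put

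$$N_0=\frac{|\Gamma|}{2\cdot3^d},\qquad\chi=\mathbf 1_{|\omega|<N_0}\min\big(1,d_\infty(\omega,\mathcal C)\big).$$

Then $|\nabla\chi|\le1$. The event $\mathcal B$ will contain $\{\chi<1\}$. By Cauchy–Schwarz,

$$\mathcal A\big((1-\chi^2)g^2\big)\le\tfrac12I(g)+C_ML\,E[g^2\mathbf 1_{\mathcal B}],\qquad I(\chi g)\le2I(g)+2E[g^2\mathbf 1_{\mathcal B}].$$

It thus suffices to prove (2.4) with $\frac14I(g)$ and $L^9$ in place of $I(g)$ and $L^{10}$, for $g$ vanishing on $\mathcal C\cup\{|\omega|\ge N_0\}$. Write $h=g^2$. If $|\omega|<N_0$, at least half of the cells are open.

**Step 2:** *Representation by a random charge.*

Apply (5.1) with $U_x=V(x)$. Each term of (1.1) is Lipschitz, translation invariant and of finite range. So $V$ enters the energy term and the contact term only through differences $V(x)-V(y)$ with $|x-y|\le2$. These are at most $C_ML^{-2}$.

The contact term has the form $L^{-2}E\int h(\omega+x)\,m^{\rm s}(dx,\omega)$, where $m^{\rm s}$ depends locally on $\omega$ and $|m^{\rm s}|\le C_M\varepsilon\nu_\omega$. Write $h(\omega+x)=D_xh+h(\omega)$. Since $\mathcal A(1)=0$, we obtain

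$$L^2\mathcal A(h)=E\int D_xh\,m^{\rm s}(dx,\omega)+\sum_c\mathrm{Cov}(F_c,h),$$

where $|F_c|\le C_M$ and $F_c$ depends only on $\omega\cap B(c,C)$. Lemma 3.1(a), with $\alpha=1$, turns this into

$$\mathcal A(h)=L^{-2}E\int D_xh\;m(dx,\omega).\tag{5.2}$$

The signed measure $m$ and the charges $m_c=m(Q_c,\cdot)$ satisfy

$$|m|\le C_M\varepsilon\nu_\omega,\qquad\|m_c\|_{c,1/3}\le C_M\varepsilon,\qquad|Em_c|\le C_M\varepsilon L^{-2}.\tag{5.3}$$

For the second bound, a term of radius $\ell$ coming from $F_{c'}$ contributes to $m_c$ only if $|c-c'|\le\ell+C$. Its radius about $c$ is then at most $2\ell+C$, and $e^{2\ell/3}\le Ce^\ell e^{-|c-c'|/3}$.

For the third bound, apply (5.2) to linear statistics $\sum_{x\in\omega}\xi(x)$. This shows that $Em$ has density

$$L^2\big(\operatorname{div}(\varrho^\lambda V)-\partial_s\varrho^{\lambda+s\eta}|_{s=0}\big).$$

By (2.3) and Lemma 3.2, its absolute value is at most $C_M\varepsilon L^{-2}$.

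**Step 3:** *Transport of the charge.*

View $\Gamma$ as a discrete torus, with edges $e$ joining cells that share a face. Let $\mathsf K=\nabla(-\Delta)^{-1}$ be the discrete gradient of its Green operator, extended by zero on constants. Its kernel obeys the standard bound $C(1+|c-c'|)^{1-d}$.

Let $o_c$ be the indicator that $c$ is open. For $|\omega|<N_0$ put

$$\hat m=\frac{\sum_cm_c}{\sum_co_c},\qquad J=\mathsf K(m-\hat m\,o),\qquad\mathsf J_c=1+\varepsilon^{-1}\max_{e\ni c}|J_e|.$$

By (5.3), removing a point changes $\hat m$ by at most $C_M\varepsilon L^{-d}$, and each $J_e$ by at most $C_M\varepsilon$.

If $c$ is good or open, let $h_c(\omega)$ be the average of $h(\omega+y)$ over $y\in Q_{c^*}$. Otherwise let $h_c=0$. Since $m-\hat m\,o$ has zero sum,

$$\int D_xh\,dm=\sum_c\int_{Q_c}\big(h(\omega+x)-h_c\big)dm+\sum_{e=(c,c')}J_e(h_{c'}-h_c)+\hat m\sum_co_c(h_c-h).\tag{5.4}$$

We will use the following consequence of (1.2): for $F\ge0$,

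$$E[Fh_c]\le\frac{C_M}\varepsilon\,E\Big[h\,w_c\,\mathbf 1_{n_c\ge2}\max_{y\in\omega}F(\omega-y)\Big].\tag{5.5}$$

Indeed, a contributing point $y$ is alone in its cell, and this cell is among the first $3(n_c\wedge n_*)$ cells of the column. There is no such point if $n_c=1$.

By (1.2) again, the last term in (5.4) has expectation at most $E[h(\hat m\,\Xi+C_M)]$, where

$$\Xi=\sum_{y\in\omega}\frac{\mathbf 1\{\text{the cell of }y\text{ is open for }\omega-y\}}{b^d\zeta(y)}-\sum_co_c,\qquad E\,\Xi=0.$$

**Step 4:** *Good cells.*

Consider the terms of (5.4) indexed by good cells, and by edges with two good ends. For the cells, use

$$|h(\omega+x)-h(\omega+y)|\le D^2+2|D|\,|g(\omega+y)|,\qquad D=g(\omega+x)-g(\omega+y).$$

For the edges, use the bound $|D|\,(|g(\omega+x)|+|g(\omega+y)|)$ instead.

Apply Young's inequality so that $D^2$ receives a small multiple of $\zeta(c)/w_c$ as its coefficient. For an edge, take $c$ to be the end with the smaller weight. By (4.2), these terms contribute to $\mathcal A(h)$ at most

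$$\tfrac1{16}I(g)+C_M\varepsilon L^{-4}E\sum_cw_c\mathsf J_c^2h_c.$$

By (5.5), this is at most

$$\tfrac1{16}I(g)+C_ML^{-4}E\Big[h\sum_c\tilde w_c\mathsf J_c^2\Big],\qquad\tilde w_c=w_c^2\,\mathbf 1_{n_c\ge2}.$$

**Step 5:** *Bad cells and collision forces.*

In the remaining terms of (5.4), bound each difference by the sum of its two non-negative parts. Let $\Gamma^\sharp$ consist of the $n_*$-crowded cells and their neighbours. By (5.5), the parts involving $h_c$ contribute at most

$$C_ML^{-2}E\Big[h\sum_{c\in\Gamma^\sharp}w_c\mathsf J_c\Big].$$

By (1.2), the same bound holds for the Lebesgue part of the integrals of $h(\omega+x)$. There remains

$$C_ML^{-2}\sum_c\Sigma\big(h\,\mathbf 1_{x\in Q_c}\,\mathbf 1_{c\text{ bad}}\big).\tag{5.6}$$

Here badness may be evaluated in $\omega+x$, by monotonicity.

To bound (5.6), we use a vector field that opens contacts, in the spirit of the cluster dilation in [FKRZ]. Fix $c$. For $x\in\omega$ put

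$$a_x=\Big(1-\min\Big\{\sum_{i=1}^j\big(|x_i-x_{i-1}|-1\big)+\operatorname{dist}(x_j,Q_c)\Big\}\Big)_+,$$

where the minimum is over chains $x=x_0,\dots,x_j$ of distinct points of $\omega$, with $j\ge0$. Then $|\nabla_xa_x|\le1$. Also $a_x=1$ for $x\in Q_c$, and $a_x=a_y$ whenever $x$ and $y$ touch.

Let $U_x=a_x\Pi(x-c)$, where $\Pi$ is the projection onto $B(0,20)$. Where $h\ne0$, the inequality $a_x>0$ forces $|x-c|\le2k+20<L/4$. So we may cut off $\Pi$ beyond distance $L/3$ to define $U$ on the torus. Since $\Pi$ is monotone, $(U_x-U_y)\cdot(x-y)\ge0$ at every contact where $h\ne0$. This quantity equals $1$ if $x\in Q_c$.

Call *cluster* a connected component of $\omega$ for links of length at most $4$. Let $N_c$ be the total size of the clusters that come within distance $1$ of $Q_c$. At most $N_c$ of the $a_x$ are non-zero.

Let $\chi_c=(1-d_\infty(\omega,\{c\text{ bad}\}))_+$. It vanishes unless $c$ is $n_*$-crowded. Applying (5.1) to $h\chi_c$ gives

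$$\Sigma\big(h\,\mathbf 1_{x\in Q_c}\mathbf 1_{c\text{ bad}}\big)\le C\,E\big[\mathbf 1_{c\in\Gamma^\sharp}N_c\,(h+|\nabla h|)\big].$$

Put $N^\sharp=\sum_{c\in\Gamma^\sharp}N_c$. Using $|\nabla h|=2|g||\nabla g|$ and collecting Steps 3–5, we obtain

$$\mathcal A(h)\le\tfrac18I(g)+C_ME\big[h(\Theta+\Theta')\big],\tag{5.7}$$

where

$$\Theta=\frac{1+|\hat m\,\Xi|}{L^2}+\frac1{L^4}\sum_c\tilde w_c\mathsf J_c^2,\qquad\Theta'=\frac1{L^2}\sum_{c\in\Gamma^\sharp}w_c\mathsf J_c+\frac{N^\sharp}{L^2}+\Big(\frac{N^\sharp}{L^2}\Big)^2.$$

The function $\Theta'$ vanishes outside $\mathcal H$. Since $\mathsf J_c\le C_ML$ and $N^\sharp\le CL^{2d}$, we always have $\Theta+\Theta'\le C_ML^8$.

**Step 6:** *The exceptional event.*

Each of the following four estimates fails with probability at most $Cn_*e^{-3k}$.

(i) *For all $n\le n_*$, the number of $n$-crowded cells is at most $Cn^d(L^d(C\varepsilon)^n+k)$.*

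By the correlation bound, there are $j$ disjoint animals witnessing $n$-crowding with probability at most $(L^d(C\varepsilon)^n)^j/j!$. This is at most $e^{-3k}$ for $j\ge e^2L^d(C\varepsilon)^n+3k$. Every $n$-crowded cell is within distance $Cn$ of a maximal disjoint family of such animals.

A cell with $n_c>n$ is $n$-crowded. For small $\varepsilon_*$, estimate (i) therefore implies

$$\sum_c\tilde w_c^2\le C\varepsilon L^d+kL^{1/10}\le C\varepsilon L^d,\qquad|\Gamma^\sharp|\le Ck\log^3L.$$

(ii) *The clusters with at least $n_*$ points have total size less than $k$.*

By Cayley's formula and the correlation bound, the probability of failure is at most

$$e^{-3k}\sum_{j\ge1}\Big(\sum_{l\ge n_*}L^d(Ce^3\varepsilon)^l\Big)^j\le e^{-3k}.$$

Boundedly many clusters come within distance $1$ of a cell. A cluster of size $l$ comes that close to at most $Cl$ cells. So (i) and (ii) give

$$N^\sharp\le Ck\log^4L+Ck^2.$$

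(iii) *We have $|\omega|<N_0$, $\ |\hat m|\le C_M\varepsilon\sqrt{k/L^d}$ and $|\Xi|\le C_M\varepsilon^{-1}\sqrt{kL^d}$.*

This follows from Lemma 3.1(b) and (5.3).

(iv) *We have $\|\mathsf J\|_{\ell^4}^2\le C_M(L^{d/2}\mathsf r_L+kL^{2-d/2})$.*

We use the following consequence of Talagrand's majorising measure theorem [Ta, Theorems 2.2.27 and 2.4.1]. Let $Z$ be a random vector with $Ee^{a\cdot Z}\le e^{|a|^2}$ for all $a$. Let $\mathcal N$ be a standard Gaussian vector and $\|\cdot\|$ a seminorm. For $s\ge1$, with probability at least $1-e^{-s}$,

$$\|Z\|\le C\Big(E\|\mathcal N\|+\sqrt s\,\sup_{|a|\le1}\|a\|\Big),$$

where $C$ is an absolute constant.

By Lemma 3.1(b), this applies to $Z_c=(m_c-Em_c)/(C_M\varepsilon)$. Take $\|a\|=\|\mathsf Ka\|_{\ell^4}$. The kernel of $\mathsf K$ has $\ell^2$ norm at most $C\sqrt{\mathsf r_L}$, and $\ell^{4/3}$ norm at most $CL^{1-d/4}$. Hence $E\|\mathcal N\|\le CL^{d/4}\sqrt{\mathsf r_L}$. By Young's convolution inequality, $\|a\|\le CL^{1-d/4}|a|$.

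The remaining part $\mathsf K(Em-\hat m\,o)$ of $J$ is pointwise at most $C_M\varepsilon L\sqrt{k/L^d}$, by (5.3) and (iii). This proves (iv).

**Step 7:** *Conclusion.*

Let $\mathcal B$ be the union of $\mathcal B_0$ and the failure events of (i)–(iv). It contains $\{\chi<1\}$. If $\delta\le1/40$, then $\psi(\mathcal B)\le e^{-k}$.

Outside $\mathcal B$, Cauchy–Schwarz gives

$$\Theta\le C_MkL^{-2}+L^{-4}\|\tilde w\|_{\ell^2}\|\mathsf J\|_{\ell^4}^2\le C_ML^{-2}\big(k+\sqrt\varepsilon\,k_L\big)\le C_MkL^{-2}.$$

In both dimensions, $\|\mathsf J\|_{\ell^4}\le C_ML^{3/4}$ outside $\mathcal B$. Hölder's inequality then gives

$$L^{-2}\sum_{c\in\Gamma^\sharp}w_c\mathsf J_c\le L^{-2+1/100}\,|\Gamma^\sharp|^{3/4}\,\|\mathsf J\|_{\ell^4}\le L^{-1/3}.$$

Together with the bound on $N^\sharp$, this yields

$$\Theta'\le C\big(L^{-1/3}+k^2L^{-2}\big)\mathbf 1_{\mathcal H}\qquad\text{outside }\mathcal B.$$

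Insert these bounds into (5.7), and estimate $E[g^2\mathbf 1_{\mathcal H}]$ by Proposition 4.3. The additional coefficient of $I(g)$ is at most

$$C_M\,\mathsf r_L\big(L^{-1/3}+k^2L^{-2}\big).$$

For $d=2$, it tends to zero. For $d=3$, it is at most $C_M\delta^2+o(1)$. Choose $\delta$ so that it is at most $\frac18$. We obtain

$$\mathcal A(g^2)\le\tfrac14I(g)+C_MkL^{-2}E[g^2]+L^9E[g^2\mathbf 1_{\mathcal B}],$$

as required in Step 1. This proves Proposition 2.4, and with it Theorems 2.1 and 2.2. ∎
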